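# Capacitary estimates and classification of solutions of the porous medium equation with absorption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all nonnegative solutions of $\partial_tu-\Delta u^m+u^q=0$ in $\mathbb R^N\times(0,\infty)$, for every $N\ge1$ and $q>m>1$. Every solution is $\sigma$-moderate, and the solutions are in one-to-one, order preserving correspondence with their precise initial traces. These traces are the Borel measures which are diffuse and quasi outer regular for the Bessel capacity $C_{2/p,p'}$, where $p=q-m+1$. Each solution is bounded above and below, with universal constants, by a capacitary potential of its trace. We deduce estimates of waiting times and a Wiener test for the singular set.

*Mathematics Subject Classification.* 35K65; 35K57; 31C15; 31C40.

*Key words.* Porous medium equation; absorption; initial trace; $\sigma$-moderate solutions; Bessel capacities; Wiener test.

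## 1 Introduction

Let $N\ge1$, $q>m>1$ and $Q=\mathbb R^N\times(0,\infty)$. By a *solution* of
$$\partial_tu-\Delta u^m+u^q=0\quad\text{in }Q\tag{1.1}$$
we mean a nonnegative continuous function satisfying (1.1) in the sense of distributions. Nothing is assumed as $t\to0$ or as $|x|\to\infty$. The initial trace problem asks for a description of all solutions by data at $t=0$.

For the semilinear equation, $m=1$, the answer was reached in several stages. Brezis and Friedman [BF] found the critical exponent $1+2/N$, and Baras and Pierre [BP2] identified the admissible bounded measures through the capacity $C_{2/q,q'}$. Marcus and Véron [MV1] attached to each solution a *rough trace*, made of a closed singular set and a Radon measure on its complement. It determines the solution in the subcritical range, but not otherwise [LG, MV1].

In [MV2], which is the starting point of this work, they proved a bilateral capacitary estimate for the maximal solution $\overline u_F$ vanishing initially outside a closed set $F$. They deduced that $\overline u_F$ is $\sigma$-moderate, that is, an increasing limit of solutions with bounded measure data. Gkikas and Véron [GV] then proved that every solution is $\sigma$-moderate and is determined by a precise trace. This programme follows the one for $\Delta u=u^q$, formulated by Dynkin and Kuznetsov [DK] and completed by Mselati [Ms], Dynkin [Dy] and Marcus [Ma].

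For $m>1$ the critical exponent is $q_c=m+2/N$. Solutions with an isolated initial singularity were classified by Kamin, Peletier, Vázquez and Véron [KP, KV, KPV]. The theory of the rough trace is due to Chasseigne [Ch] and to Chasseigne and Vázquez [CV]. For $q\ge q_c$, necessary conditions and sufficient conditions on bounded measure data, involving different capacities, appear in [Ch] and in Bidaut-Véron and Nguyen [BN]. To our knowledge, no counterpart of the results of [MV2] or [GV] was known for $m>1$.

Here we solve the initial trace problem for all $q>m>1$. Throughout,
$$p=q-m+1,\qquad p'=\frac p{p-1},\qquad \operatorname{Cap}=C_{2/p,p'}.$$
A set is *polar* if its capacity is zero. A measure is *diffuse* if it vanishes on polar Borel sets. A Borel set $O$ is *quasi-open* if there are open sets $G$ of arbitrarily small capacity such that $O\cup G$ is open. Measures are nonnegative, and $\|\mu\|$ is the total mass of $\mu$.

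**Definition 1.1.** A solution $u$ is *moderate* if $\sup_{t>0}\int u(x,t)\,dx<\infty$. It then has a finite measure $\mu$ as initial datum and is determined by it (Lemma 2.1); we write $u=u_\mu$. A solution is *$\sigma$-moderate* if it is the limit of an increasing sequence of moderate solutions. The *precise trace* of an arbitrary solution $u$ is
$$\operatorname{tr}(u)(E)=\sup\{\mu(E):u_\mu\text{ moderate},\ u_\mu\le u\},\qquad E\text{ Borel}.$$

Let $\mathfrak T_p$ be the set of diffuse Borel measures $\nu$, with values in $[0,\infty]$, such that
$$\nu(E)=\inf\{\nu(O):O\supset E,\ O\text{ quasi-open}\}\qquad\text{for all Borel }E.\tag{1.2}$$
For the Newtonian capacity this class goes back to Dal Maso [DM]. Our main result is the following.

**Theorem 1.2.** *Let $N\ge1$ and $q>m>1$.*

*(i) Every solution of (1.1) is $\sigma$-moderate.*

*(ii) The map $\operatorname{tr}$ is a bijection from the set of all solutions onto $\mathfrak T_p$, and $u\le v$ if and only if $\operatorname{tr}(u)\le\operatorname{tr}(v)$. The solution with trace $\nu$ is*
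$$u_\nu=\sup\{u_\mu:\mu\le\nu,\ \|\mu\|<\infty\}.\tag{1.3}$$

*(iii) Let $\Omega$ be the largest open set in which $\nu\in\mathfrak T_p$ is locally finite. As $t\to0$, $u_\nu(\cdot,t)\to\nu$ weakly in $\Omega$, and $\int_Uu_\nu(x,t)\,dx\to\infty$ for every open set $U\not\subset\Omega$.*

Thus the ordered set of all solutions depends only on $N$ and $q-m$. If $q<q_c$, points have positive capacity and $\mathfrak T_p$ consists of all outer regular Borel measures. In that range the theorem says that every rough trace, with an arbitrary closed singular set, is attained by exactly one solution.

To measure the size of a solution we use the following potential. Put
$$A_\rho\mu(x)=\frac{\mu(B_\rho(x))}{\rho^N},\qquad \mathcal E_\delta(\mu)=\int_0^\delta\!\!\int_{\mathbb R^N}(A_\rho\mu)^p\,dx\,\rho\,d\rho .$$

**Definition 1.3.** The *capacitary density* of $\nu\in\mathfrak T_p$ is
$$\Theta_\nu(x,\rho)=\rho^{-N}\sup\big\{\|\sigma\|:\ \sigma\le\nu\mathbf 1_{B_\rho(x)},\ \mathcal E_\rho(\sigma)\le\|\sigma\|<\infty\big\}.$$
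With the convention $\sup\emptyset=0$, its *capacitary potential* is
$$W_\nu(x,t)=\sup\Big\{\big(\rho^2/t\big)^{\frac1{m-1}}:\ \rho>0,\ \big(\rho^2/t\big)^{\frac1{m-1}}\le\Theta_\nu(x,\rho)\Big\}.$$

**Theorem 1.4.** *There is $C=C(N,m,q)$ such that every solution $u$, with trace $\nu$, satisfies*
$$C^{-1}W_\nu(x,t/C)\le u(x,t)\le C\,W_\nu(x,Ct)\qquad\forall(x,t)\in Q.\tag{1.4}$$

The dilation of time accounts for the free boundary. For a closed set $F$, let $\underline u_F$ be the supremum of the moderate solutions with data carried by $F$. The two main theorems of [MV2] take the following form.

**Corollary 1.5.** *Among the solutions tending to $0$ in $L^1_{\rm loc}(F^c)$ as $t\to0$ there is a largest one, $\overline u_F$, and $\overline u_F=\underline u_F$. It satisfies (1.4), and its trace $\nu$ has density*
$$\Theta_\nu(x,\rho)\approx\rho^{-\frac2{q-m}}\,C_{2/p,p'}\Big(\frac{F-x}\rho\cap B_1\Big).\tag{1.5}$$

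The semilinear proofs rely on the heat kernel, on the fact that a sum of solutions is a supersolution, and on a convexity argument which turns $\overline u_F\le C\underline u_F$ into an equality. These tools are unavailable when $m>1$. We prove instead that an initial datum can be reduced to one of controlled Besov norm while losing an arbitrarily small fraction of the mass that survives at time $T$ (Theorem 3.1). The key is a Harnack inequality for the adjoint linearized equation, which holds uniformly in spite of the degeneracy. The method uses $m>1$; fast diffusion is not treated.

Section 2 contains the estimates from above. In Section 3 we estimate a solution from below by moderate ones. Section 4 proves the main theorems and gives applications. A martingale inequality is proved in the Appendix.

## 2 Estimates from above

*Some notations.* The positive constants $c,C$ depend only on $N,m,q$ unless otherwise indicated, and $\approx$ denotes two-sided comparability with such constants. We write $u(t)=u(\cdot,t)$ and
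$$\gamma=\frac{q-1}{m-1}>1,\qquad \ell(t)=t^{\frac{\gamma-1}{2\gamma}},\qquad b(\rho,t)=\rho^N\big(\rho^2/t\big)^{\frac1{m-1}}.$$
To a solution $u$ we attach
$$a=mu^{m-1},\qquad r=\sqrt{ta},\qquad V=u^{q-1}=(a/m)^\gamma .$$
The length $r$ is the local diffusion scale. Note that $(m-1)(\gamma-1)=p-1$.

### 2.1 Capacities and Besov spaces

On positive measures, $\mathcal E_1^{1/p}$ is equivalent to the norm of $B^{-2/p,p}$. The energy $\mathcal E_\delta(\mu)$ is monotone in $\mu$, is weakly lower semicontinuous, and is not increased by mollification. Covering a ball by balls of half its radius gives
$$\mathcal E_{2\delta}(\mu)\le C\mathcal E_\delta(\mu).\tag{2.1}$$

Wolff's inequality [AH, §4.5] gives $\mathcal E_1(\mu)\approx\|G_{2/p}*\mu\|_{L^p}^p$, where $G_{2/p}$ is the Bessel kernel. (If $q<q_c$, both sides are comparable to the sum of $\mu(K)^p$ over the unit lattice cubes $K$.) We use three classical facts.

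**(C1)** [AH, §2.5] For Borel $E$, $\operatorname{Cap}(E)^{1/p'}\approx\sup\|\mu\|/\mathcal E_1(\mu)^{1/p}$, the supremum being over nonzero finite measures with compact support in $E$. In particular, if $\mathcal E_1(\mu)<\infty$, then $\mu$ is diffuse and
$$\mu(E)\le C\mathcal E_1(\mu)^{1/p}\operatorname{Cap}(E)^{1/p'}.\tag{2.2}$$

**(C2)** [FP, BP1] Every finite diffuse measure is the limit of an increasing sequence of compactly supported measures of finite energy.

**(C3)** [Fu] Every family of quasi-open sets has a countable subfamily whose union contains each member of the family up to a polar set.

Polar Borel sets are quasi-open. So are countable unions and finite intersections of quasi-open sets.

### 2.2 Bounded data and moderate solutions

We recall the standard theory of (1.1); see [ACP, Ch, CV, Va]. Every solution satisfies
$$tV\le\frac1{q-1},\qquad\text{hence}\qquad r(x,t)\le C\ell(t).\tag{2.3}$$
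By (2.3) and [DB], the set of solutions is compact for locally uniform convergence in $Q$.

Each bounded $g\ge0$ is the datum, in $L^1_{\rm loc}$, of a unique bounded solution $S_tg$. This solution obeys the comparison principle and depends continuously on $g$ for bounded a.e. convergence. Every solution satisfies $u(t+\tau)=S_tu(\tau)$. Moreover
$$\int(S_tf-S_tg)_+\le\int(f-g)_+,\tag{2.4}$$
where one integrates over $\mathbb R^N$, or over a period cell for periodic data. Smooth, strictly positive, periodic data give solutions with the same properties up to $t=0$.

**Lemma 2.1.** *If $u$ is moderate, then $u(t)$ converges weakly to a finite measure $\mu$ as $t\to0$, and*
$$\int u(t)+\int_0^t\!\!\int u^q=\|\mu\|.\tag{2.5}$$
*The measure $\mu$ determines $u$, and $u_\mu\le u_{\mu'}$ if and only if $\mu\le\mu'$.*

*Proof.* By (2.3), $\int_0^t\!\int u^m\le C\ell(t)^2\sup_s\int u(s)$. Testing (1.1) with cut-off functions shows that $u^q\in L^1(Q)$, that $\mu$ exists, and that
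$$\Big|\int u(t)\chi+\int_0^t\!\!\int u^q\chi-\int\chi\,d\mu\Big|\le C\ell(t)^2\|\Delta\chi\|_\infty\sup_s\int u(s)\qquad\forall\chi\in C_c^\infty.\tag{2.6}$$
Letting $\chi\uparrow1$ gives (2.5).

Let $U^\tau$ solve $\partial_tU=\Delta U^m$ for $t>\tau$, with $U^\tau(\tau)=u(\tau)$. As $\tau\downarrow0$, $U^\tau$ increases to a solution $U\ge u$ of the same equation. Conservation of mass gives $\int(U-u)(t)=\int_0^t\!\int u^q\to0$. By Pierre's uniqueness theorem [Pi], $U$ is the solution $U_\mu$ of the porous medium equation with datum $\mu$, and $U_\mu$ is monotone in $\mu$.

If $u,u'$ are moderate with data $\mu\le\mu'$, it follows that $\int(u-u')_+(s)\le\int(U_{\mu'}-u')(s)\to0$ as $s\to0$. Hence $u\le u'$ by (2.4). The converse is clear. ∎

### 2.3 Pointwise estimates

The first estimate is of Aronson–Bénilan type [AB]. The device of adding the reaction term to the Laplacian of the pressure comes from [PQV]. What matters here is that the exponent $\kappa$ is strictly positive.

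**Lemma 2.2.** *There is $\kappa=\kappa(N,m,q)\in(0,1)$ such that, for every solution,*
$$t^{-\kappa}r^2(x,t)\text{ is nondecreasing in }t,\qquad \Delta r^2\ge-1,\tag{2.7}$$
$$r^2(y,s)\le C(s/t)^\kappa\big(r^2(x,t)+|x-y|^2\big)\qquad\forall x,y\in\mathbb R^N,\ 0<s\le t/2.\tag{2.8}$$

*Proof.* Approximating $u(\tau)$ and then letting $\tau\to0$, we may assume that $u$ is smooth, positive and periodic up to $t=0$. Put $P=a/(m-1)$ and $F=\Delta P-V$. Then $P_t=aF+|\nabla P|^2$ and $V_t=(q-1)VF+\nabla V\cdot\nabla P$. Therefore
$$F_t=a\Delta F+2m\nabla P\cdot\nabla F+(m-1)F^2-(q-m)VF+\nabla P\cdot\nabla V+2|D^2P|^2 .$$
Here $\nabla P\cdot\nabla V\ge0$ and $|D^2P|^2\ge(F+V)^2/N$. Choose $\alpha\in\big(\frac1{q-1},\frac1{m-1}\big)$ so close to $\frac1{m-1}$ that
$$(m-1)\alpha^2+\frac2N\Big(\alpha-\frac1{q-1}\Big)^2>\alpha.$$
At a first zero of $F+\alpha/t$ we would have $F_t\le\alpha/t^2$, whereas the equation and (2.3) give $F_t>\alpha/t^2$. Hence $F>-\alpha/t$.

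Set $\kappa=1-(m-1)\alpha$. Then $\Delta r^2\ge\kappa-1$, and $w=t^{-\kappa}r^2$ satisfies $w_t\ge t^{\kappa-1}|\nabla w|^2/(m-1)$. This gives (2.7). Integrating along the segment from $y$ to $x$, run at constant speed in the variable $t^\kappa$, we get
$$w(y,s)\le w(x,t)+\frac{C|x-y|^2}{t^\kappa-s^\kappa},$$
which implies (2.8). ∎

We say that two solutions $v\le u$ *agree initially* in an open set $U$ if $u(t)-v(t)\to0$ in $L^1_{\rm loc}(U)$ as $t\to0$. If $v=0$, we say that $u$ *vanishes initially* in $U$.

**Lemma 2.3.** *Let $v\le u$ agree initially in $B_{3\Lambda R}(z)$, where $\Lambda\ge1$. Assume that the scale $r$ of $u$ satisfies $r^2(y,t)\le2(R^2+|y-z|^2)$ for some $t$ and all $y$. Then, for every $k>0$,*
$$\int_{B_R(z)}(u-v)(t)\le C_k\Lambda^{-k}\,b(R,t).$$

*Proof.* The function $w=u-v$ satisfies $\partial_sw\le\Delta(u^m-v^m)$, with $0\le u^m-v^m\le aw$. These relations and (2.7) are invariant under the scalings of the porous medium equation, so we may take $z=0$ and $R=t=1$. Write $\langle y\rangle^2=1+|y|^2$. For $s\le1$, (2.7) gives
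$$a\le2s^{\kappa-1}\langle y\rangle^2,\qquad w\le\big(2\langle y\rangle^2/s\big)^{\frac1{m-1}}.$$

Let $\omega(y)=\chi(y/\Lambda)/\langle y\rangle$, where $\chi\in C_c^\infty(B_2)$ is a cut-off equal to $1$ on $B_1$. Then $\langle y\rangle|\nabla\omega|+\langle y\rangle^2|\Delta\omega|\le C(\omega+\Lambda^{-1})$. For integers $n>2$ and $s\le1$ it follows that
$$\langle y\rangle^2|\Delta\omega^n|\le C_n(\omega^n+\Lambda^{-2}\omega^{n-2})\le C_n\big(s^{-\kappa/2}\omega^n+s^{\kappa(n-2)/4}\Lambda^{-n}\mathbf 1_{B_{2\Lambda}}\big).$$
The last step distinguishes whether or not $\omega^2\ge s^{\kappa/2}\Lambda^{-2}$. Thus, for large $n$, $I(s)=\int w(s)\omega^n$ satisfies
$$I'\le C_ns^{\kappa/2-1}I+C_n\Lambda^{N+\frac2{m-1}-n},\qquad I(0+)=0.$$
Gronwall's lemma concludes the proof. ∎

By (2.3), the hypothesis on $r$ always holds with $R=C\ell(t)$. Suppose that $v\le u$ agree initially in $B_d(z)$. Covering $B_{d/2}(z)$ by balls of radius $R$, we find
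$$\int_{B_{d/2}(z)}(u-v)(t)\le C_k\,d^Nt^{-\frac1{q-1}}\big(\ell(t)/d\big)^k\qquad\text{if }d\ge C\ell(t).\tag{2.9}$$
For large $k$, the right-hand side tends to $0$ both as $t\to0$ and as $d\to\infty$. In particular, *initial agreement in an open set is preserved under locally uniform limits.*

Given a solution $u$ and $\chi\in C_c(\mathbb R^N)$ with $0\le\chi\le1$, let $u^\chi$ be any limit point of $S_t(\chi u(\tau))$ as $\tau\to0$. Then $u^\chi\le u$. By the preceding observation, $u^\chi$ agrees initially with $u$ in the interior of $\{\chi=1\}$ and vanishes initially outside $\operatorname{supp}\chi$. If $u=u_\mu$, then $\int u^\chi(t)\le\int\chi\,d\mu$.

**Lemma 2.4.** *If $u(x,t)>0$, there is $\rho\in[r(x,t),C\ell(t)]$ such that*
$$\int v(t)\ge c\,b(\rho,t)$$
*for every solution $v\le u$ which agrees initially with $u$ in $B_\rho(x)$.*

*Proof.* Let $z$ maximize $y\mapsto r^2(y,t)-|y-x|^2$, and put $R=r(z,t)$. Then $R^2\ge r^2(x,t)+|z-x|^2$, and for all $y$
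$$r^2(y,t)\le R^2+|y-x|^2-|z-x|^2\le2(R^2+|y-z|^2).$$
By (2.7), the mean of $r^2(\cdot,t)$ over $B_R(z)$ is at least $R^2/2$. Since $r^2\le4R^2$ there, $r\ge R/2$ on a fixed fraction of this ball. Hence $\int_{B_R(z)}u(t)\ge c\,b(R,t)$. Apply Lemma 2.3 with a large fixed $\Lambda$, and take $\rho=(3\Lambda+1)R$. ∎

The choice $v=0$ gives a universal speed of propagation. If $u$ vanishes initially outside a closed set $F$, then
$$u(x,t)=0\qquad\text{whenever }\operatorname{dist}(x,F)\ge C\ell(t).\tag{2.10}$$

### 2.4 Global $L^q$-estimates

**Lemma 2.5.** *Let $u_\mu$ be moderate, $T>0$ and*
$$\delta=C\min\Big\{\ell(T),\ \big(T\|\mu\|^{m-1}\big)^{\frac1{N(m-1)+2}}\Big\}.$$
*Then $u_\mu(T)$ is supported within distance $\delta$ of $\operatorname{supp}\mu$, and $\int_0^T\!\int u_\mu^q\le C\mathcal E_\delta(\mu)$.*

*Proof.* Let $t\le T$ and $u_\mu(x,t)>0$. Take $\rho$ from Lemma 2.4 and $v=u_\mu^\chi$, where $\mathbf 1_{B_\rho(x)}\le\chi\le\mathbf 1_{B_{2\rho}(x)}$. We obtain $\mu(B_{2\rho}(x))\ge c\,b(\rho,t)$. This gives $4\rho\le\delta$ and the assertion on the support.

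For $s\in[2\rho,4\rho]$ we also have $u_\mu(x,t)\le(s^2/t)^{1/(m-1)}$ and $t\ge t_s:=cs^2(A_s\mu(x))^{1-m}$. Therefore
$$\int_0^Tu_\mu^q(x,t)\,dt\le C\int_0^\delta\!\!\int_{t_s}^\infty\Big(\frac{s^2}t\Big)^{\frac q{m-1}}dt\,\frac{ds}s=C\int_0^\delta(A_s\mu(x))^p\,s\,ds .$$
It remains to integrate in $x$. ∎

**Lemma 2.6.** *(i) Let $u_{\mu_n}$ be moderate, with data supported in a fixed ball and converging weakly to $\mu$. If $\lim_{\delta\to0}\limsup_n\mathcal E_\delta(\mu_n)=0$, then $u_\mu$ exists and $u_{\mu_n}\to u_\mu$.*

*(ii) The solution $u_\mu$ exists for every finite diffuse $\mu$, and $\mu_n\uparrow\mu$ implies $u_{\mu_n}\uparrow u_\mu$.*

*Proof.* (i) By (2.6) and Lemma 2.5,
$$\Big|\int u_{\mu_n}(t)\chi-\int\chi\,d\mu_n\Big|\le C_\chi\big(\ell(t)^2\|\mu_n\|+\mathcal E_{C\ell(t)}(\mu_n)\big).$$
So every limit point of $(u_{\mu_n})$ is moderate with datum $\mu$.

(ii) If $\mu$ has compact support and finite energy, apply (i) to its mollifications. Next suppose that $\mu_n\uparrow\mu$ and that each $u_{\mu_n}$ exists. By (2.5), $u=\lim u_{\mu_n}$ satisfies $\int(u-u_{\mu_n})(t)\le\|\mu\|-\|\mu_n\|$ for all $t$. Hence $u=u_\mu$. Now use (C2). ∎

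## 3 Estimate from below

This section is devoted to the following approximation theorem.

**Theorem 3.1.** *Let $u$ be a solution which vanishes initially outside a ball. Let $T>0$, $\varepsilon\in(0,1)$ and $M=\int u(T)$. There is a moderate solution $u_\sigma\le u$ such that*
$$\int u_\sigma(T)\ge(1-\varepsilon)M,\qquad\|\sigma\|+\mathcal E_{\ell(T)}(\sigma)\le C\varepsilon^{-C}M.\tag{3.1}$$

We first consider $v(t)=S_tg$, where $g$ is smooth, strictly positive and periodic, with period cell $\mathbb T$. The functions $a,r,V$ now refer to $v$. No constant will depend on $g$, $T$ or $\mathbb T$. Set
$$M(g)=\int_{\mathbb T}S_Tg,\qquad J_g(x)=\int_0^TV(x,t)\,dt .$$
Both are nondecreasing in $g$. By (2.3), replacing $T$ by a fixed multiple of $T$ changes $J_g$ by at most a constant.

We shall see that the part of $g$ where $J_g$ is large has little influence on $M(g)$, and that the rest has controlled energy.

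### 3.1 Estimates for the linearized equation

For $0\le\beta\le1$, let $\phi=\phi_\beta>0$ be the periodic solution of
$$\phi_t+a\Delta\phi-\beta qV\phi=0\quad(0\le t<T),\qquad\phi(T)=1,\tag{3.2}$$
extended by $1$ for $t>T$. The linearization of (1.1) at $v$ is $\mathcal Lw=w_t-\Delta(aw)+qVw$, and (3.2) with $\beta=1$ is the adjoint equation. Thus, for smooth periodic $\xi$,
$$\frac d{ds}M(g+s\xi)\Big|_{s=0}=\int_{\mathbb T}\xi\,\phi_1(\cdot,0).\tag{3.3}$$

**Lemma 3.2.** *Uniformly in $\beta$, we have $|t\phi_t|\le C\phi$. Moreover, if $y,y'\in\overline B_d(z)$ and $t',t''\in[s/2,2s]$, then*
$$\phi(y,t')\le C\Big(1+\frac d{r(z,s)}\Big)^C\phi(y',t'').\tag{3.4}$$

*Proof.* Put $\zeta=t\phi_t/\phi$ and $H=1+ta_t/a$. By (2.7), $H\ge\kappa$. Divide (3.2) by $a$, differentiate in $t$, and multiply by $a$. This gives
$$(\partial_t+a\Delta-\beta qV)\phi_t=\frac{a_t}a\big(\phi_t+\beta q(\gamma-1)V\phi\big),$$
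and hence
$$t\big(\zeta_t+a\Delta\zeta+2a\nabla\log\phi\cdot\nabla\zeta\big)=H\Big(\zeta+\beta q(\gamma-1)\,tV\,\frac{H-1}H\Big).$$
The factors $tV$ and $(H-1)/H$ are bounded by universal constants. The left-hand side is nonpositive at an interior maximum of $\zeta$ and nonnegative at an interior minimum. Since $\zeta=0$ at $t=0$ and $\zeta=\beta qTV$ at $t=T$, we obtain $|\zeta|\le C$. Returning to (3.2), we also get
$$r^2|\Delta\phi|\le C\phi\quad\text{in }Q .$$

Let $t=Cs\,(1+d/r(z,s))^{2/\kappa}$, with $C$ large. By (2.8), for $y\in B_{2d}(z)$,
$$r^2(y,t)\ge c(t/s)^\kappa r^2(z,s)-4d^2\ge d^2.$$
So $|\Delta\phi(t)|\le Cd^{-2}\phi(t)$ in $B_{2d}(z)$. The elliptic Harnack inequality gives $\phi(y,t)\le C\phi(y',t)$ for $y,y'\in\overline B_d(z)$. By the bound on $\zeta$, passing from time $t$ to $t'$ or $t''$ costs a factor at most $C(t/s)^C$. ∎

**Lemma 3.3.** *There is $\beta_0=\beta_0(N,m,q)\in(0,1)$ such that $\int_{\mathbb T}g\,\phi_{\beta_0}(\cdot,0)\le M(g)$.*

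*Proof.* Let $h=v+(m-1)tv_t$, the generator of the scaling used by Bénilan and Crandall [BC]. Since $\mathcal L(tv_t)=v_t$ and $\mathcal Lv=(1-m)v_t+(q-m)v^q$, we have $\mathcal Lh=(q-m)v^q$. Hence
$$\frac d{dt}\int_{\mathbb T}h\phi=\int_{\mathbb T}\big((q-m)v^q-(1-\beta)qVh\big)\phi .$$
Now $qVh=qv^q+(m-1)t\,\partial_t(v^q)$, $h(0)=g$, and $\int_{\mathbb T}h(T)=M(g)-(m-1)T\int_{\mathbb T}v^q(T)$. An integration by parts in time yields
$$\int_{\mathbb T}g\phi(\cdot,0)=M(g)-\beta(m-1)T\int_{\mathbb T}v^q(T)-\int_0^T\!\!\int_{\mathbb T}\Big(q-m-(1-\beta)\big(p-(m-1)\zeta\big)\Big)v^q\phi .$$
As $q>m$ and $|\zeta|\le C$, the last integrand is nonnegative for $\beta$ close to $1$. ∎

### 3.2 Estimates of the absorption along diffusion paths

The next lemma converts the gap $1-\beta_0$ into an exponential gain.

**Lemma 3.4.** *For every $x$, $\ \phi_1(x,0)\le Ce^{-cJ_g(x)}\phi_{\beta_0}(x,0)$.*

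*Proof.* Let $X$ solve $dX_t=\sqrt{2a(X_t,t)}\,dB_t$ in $\mathbb R^N$, with $X_0=x$. Here $B$ is a Brownian motion with filtration $(\mathcal F_t)$. Put $Z=q\int_0^TV(X_t,t)\,dt$. The Feynman–Kac formula gives $\phi_\beta(x,0)=\mathbb E\,e^{-\beta Z}$.

Let $\mathbb P^\beta$ be the probability with density $e^{-\beta Z}/\phi_\beta(x,0)$. Then $-\partial_\beta\log\phi_\beta(x,0)=\mathbb E^\beta Z$. After integration over $[\beta_0,1]$, the lemma follows from
$$J_g(x)\le C\,\mathbb E^\beta Z+C,\tag{3.5}$$
which we now prove.

*Step 1: one dyadic interval.* For $I=[s,2s]\subset(0,T]$, put
$$\Sigma=\int_Ia(X_t,t)\,dt,\qquad D=\sup_{t\in I}|X_t-X_s|.$$
Conditionally on $\mathcal F_s$, the density of $\mathbb P^\beta$ on $\mathcal F_{2s}$ is
$$\Pi=\exp\Big(-\beta q\int_IV(X_t,t)\,dt\Big)\frac{\phi(X_{2s},2s)}{\phi(X_s,s)}.$$
The exponent is bounded, by (2.3). There is $t_*\in I$ with $r^2(X_{t_*},t_*)\ge\Sigma$. Applying (3.4) at the point $(X_{t_*},t_*)$, with $d=2D$, we find
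$$\Pi+\Pi^{-1}\le C\big(1+D/\sqrt\Sigma\big)^C .$$

Write $\mathbb E_s$ for the expectation given $\mathcal F_s$. By Lemma A.1, both $\mathbb E_s[\Pi D^{2\gamma}]$ and $\mathbb E_s[\Pi^{-1}\Sigma^\gamma]$ are at most $C\,\mathbb E_s\Sigma^\gamma$. Since
$$(\mathbb E_s\Sigma^\gamma)^2\le\mathbb E_s[\Pi\Sigma^\gamma]\ \mathbb E_s[\Pi^{-1}\Sigma^\gamma],$$
we also have $\mathbb E_s\Sigma^\gamma\le C\,\mathbb E_s[\Pi\Sigma^\gamma]$. Combining these bounds with Hölder's inequality,
$$\mathbb E^\beta D^{2\gamma}\le C\,\mathbb E^\beta\Sigma^\gamma\le Cs^{\gamma-1}\,\mathbb E^\beta\!\int_IV(X_t,t)\,dt.\tag{3.6}$$

*Step 2: summation.* For $j\ge0$, let $I_j=[2^{-j-1}T,2^{-j}T]$ and $z_j=\mathbb E^\beta\int_{I_j}V(X_t,t)\,dt$. If $t\in I_j$, then $|X_t-x|$ is at most the sum of the quantities $D$ for the intervals $I_i$, $i\ge j$. By (3.6), Minkowski's inequality and Young's inequality for sequences,
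$$\mathbb E^\beta\!\int_0^T\frac{|X_t-x|^{2\gamma}}{t^\gamma}\,dt\le C\sum_{j\ge0}\Big(\sum_{i\ge j}2^{-(i-j)\frac{\gamma-1}{2\gamma}}z_i^{\frac1{2\gamma}}\Big)^{2\gamma}\le C\sum_iz_i\le C\,\mathbb E^\beta Z .$$
Finally, (2.8) gives
$$V(x,t/2)\le CV(X_t,t)+Ct^{-\gamma}|X_t-x|^{2\gamma}.$$
Integrating over $(0,T)$ and applying $\mathbb E^\beta$, we obtain (3.5). ∎

**Lemma 3.5.** *Let $L\ge1$ and $f=g\mathbf 1_{\{J_g\le L\}}$. Then*
$$\int_{\mathbb T}f\le e^{CL}M(g),\qquad\int_0^{2\ell(T)}(A_\rho f(x))^{p-1}\rho\,d\rho\le e^{CL}\quad\text{whenever }f(x)>0.\tag{3.7}$$

*Proof.* Let $Y$ be the diffusion with generator $v^{m-1}\Delta$, and let $\mathbb E_y$ refer to the starting point $Y_0=y$. Since $v_t=\Delta(v^{m-1}v)-Vv$ is the forward equation of $Y$ killed at rate $V$,
$$\int v(t)\chi=\int g(y)\,\mathbb E_y\Big[e^{-\int_0^tV(Y_s,s)ds}\chi(Y_t)\Big]dy\tag{3.8}$$
for Borel $\chi\ge0$. This holds on $\mathbb R^N$, and on $\mathbb T$ if $\chi$ is periodic.

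Let $R\ge r(x,2t)$. By (2.8), $a(y,s)\le Cs^{\kappa-1}t^{-\kappa}(R^2+|y-x|^2)$ for $s\le t$. Itô's formula and Gronwall's lemma then give
$$\mathbb E_y\big(R^2+|Y_t-x|^2\big)^\gamma\le CR^{2\gamma}\qquad\forall y\in B_R(x).\tag{3.9}$$
Take $x=y$ and $R=r(y,2t)$. Using the bound on $a$ once more, we get $\mathbb E_yV(Y_t,t)\le CV(y,2t)$. Hence
$$\mathbb E_y\int_0^TV(Y_t,t)\,dt\le CL\qquad\text{if }J_g(y)\le L.\tag{3.10}$$
The first inequality in (3.7) follows from (3.8) with $\chi=1$, (3.10) and Jensen's inequality.

Now let $t\le T$, $\rho\ge r(x,2t)$ and $y\in B_\rho(x)$, with $J_g(y)\le L$. By (3.9), (3.10) and Chebyshev's inequality, with probability at least $1/2$ we have both $Y_t\in B_{C\rho}(x)$ and $\int_0^TV(Y_s,s)\,ds\le CL$. So (3.8) and (2.8) give
$$\int_{B_\rho(x)}f\le e^{CL}\int_{B_{C\rho}(x)}v(t)\le e^{CL}\,b(\rho,t).$$
We use this with $t=t(\rho):=\max\{t\le T:r(x,2t)\le\rho\}$. As $r(x,\cdot)$ is increasing,
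$$t(\rho)^{1-\gamma}=T^{1-\gamma}+(\gamma-1)\int_0^T\mathbf 1_{\{r(x,2t)>\rho\}}\,t^{-\gamma}dt .$$
Recalling that $\ell(T)^{2\gamma}=T^{\gamma-1}$, we conclude that
$$\int_0^{2\ell(T)}(A_\rho f(x))^{p-1}\rho\,d\rho\le e^{CL}\int_0^{2\ell(T)}\rho^{2\gamma-1}t(\rho)^{1-\gamma}d\rho\le e^{CL}\Big(1+\int_0^T\frac{r^{2\gamma}(x,2t)}{t^\gamma}dt\Big).$$
The last integral is at most $C(1+J_g(x))$, and $J_g(x)\le L$ where $f(x)>0$. ∎

### 3.3 Truncation of the initial datum

The derivative (3.3) changes as mass is removed, so the set where $J_g$ is large has to be emptied gradually.

**Proposition 3.6.** *For every integer $L\ge1$ there is a periodic function $f$, with $0\le f\le g$, which satisfies (3.7) and $M(f)\ge(1-Ce^{-cL})M(g)$.*

*Proof.* Let $\mathcal G$ be the set of smooth, strictly positive, periodic functions $f\le g$. Fix a smooth $\eta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For $k\ge1$ define $\mathcal H_k:\mathcal G\to\mathcal G$ by
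$$\mathcal H_kf=\big(1-\tfrac12\eta(J_f-k)\big)f .$$

*Step 1: one halving.* The function $\frac12S_{2^{1-m}t}f$ is a subsolution of (1.1) with datum $f/2$. Therefore $J_{f/2}\ge cJ_f-C$.

Let $f_s=(1-s\,\eta(J_f-k))f$ for $0\le s\le1/2$. Since $f_s\ge f/2$, we have $J_{f_s}\ge ck-C$ wherever $\eta(J_f-k)>0$. Apply (3.3) and Lemmas 3.4 and 3.3 to the datum $f_s$. With $\phi_\beta$ relative to that datum,
$$-\frac d{ds}M(f_s)=\int_{\mathbb T}\eta(J_f-k)f\,\phi_1(\cdot,0)\le Ce^{-ck}\int_{\mathbb T}f_s\,\phi_{\beta_0}(\cdot,0)\le Ce^{-ck}M(g).$$
Thus
$$M(f)-M(\mathcal H_kf)\le Ce^{-ck}M(g).\tag{3.11}$$

*Step 2: descent by one level.* Say that $f\in\mathcal G$ has property $(P_k)$ if
$$\int_{\mathbb T\cap\{J_f>k\}}f\le e^{-k}M(g).$$
Suppose that $f$ has $(P_{k+1})$. By Lemma 3.5, $\int_{\mathbb T}f\le e^{Ck}M(g)$. Let $f'=\mathcal H_k^nf$. Since $J$ does not increase under $\mathcal H_k$, a point where $J_{f'}>k$ had $J>k$ at every step, and so $f'=2^{-n}f$ there. Hence $f'$ has $(P_k)$ for some $n\le Ck$. By (3.11),
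$$M(f)-M(f')\le Cke^{-ck}M(g).$$

*Step 3: conclusion.* As $J_g$ is bounded, $g$ has $(P_k)$ for all large $k$. After finitely many applications of Step 2 we reach $\tilde f\in\mathcal G$ with property $(P_L)$ and
$$M(g)-M(\tilde f)\le C\sum_{k\ge L}ke^{-ck}M(g).$$
Put $f=\tilde f\mathbf 1_{\{J_{\tilde f}\le L\}}$. By (2.4), $M(\tilde f)-M(f)\le e^{-L}M(g)$. Lemma 3.5, applied to $\tilde f$, gives (3.7). ∎

*Proof of Theorem 3.1.* First let $0\le g_0\in C_c(\mathbb R^N)$ and $M_0=\int S_Tg_0$. We claim that for each integer $L\ge1$ there is $f$ with $0\le f\le g_0$ and
$$\int S_Tf\ge(1-Ce^{-cL})M_0,\qquad\|f\|_{L^1}+\mathcal E_{\ell(T)}(f)\le e^{CL}M_0.\tag{3.12}$$

We may assume $M_0>0$. By (2.10), we can choose a cell $\mathbb T$ whose interior contains the supports of $S_tg_0$ for $t\le T$. For data below $g_0$, periodization then commutes with $S_t$ up to time $T$. Let smooth, strictly positive, periodic $g_n$ converge uniformly to the periodization of $g_0$, and let $f_n\le g_n$ be given by Proposition 3.6.

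We have $f_n-\min(f_n,g_0)\to0$ in $L^1(\mathbb T)$. By (2.4), $f=\min(f_n,g_0)$ therefore satisfies the two mass bounds in (3.12) for large $n$. The energy bound follows from (3.7), because Fubini's theorem gives
$$\int(A_\rho f)^p\le C\int f\,(A_{2\rho}f)^{p-1}.$$

By (2.10), we may apply the claim to $g_0=u(\tau)$, obtaining $f_\tau$. The corresponding $M_0=\int u(T+\tau)$ tends to $M$ as $\tau\to0$. Along a sequence $\tau\to0$, $f_\tau$ converges weakly to a measure $\tilde\sigma$, and $S_tf_\tau\le u(t+\tau)$ converges to a moderate solution $u_\sigma\le u$.

The supports at time $T$ are uniformly bounded, so $\int u_\sigma(T)\ge(1-Ce^{-cL})M$. For $0\le\chi\in C_c^\infty$, (2.6) gives $\int u_\sigma(t)\chi\le\int\chi\,d\tilde\sigma+O(\ell(t)^2)$, so $\sigma\le\tilde\sigma$. By lower semicontinuity, $\|\sigma\|+\mathcal E_{\ell(T)}(\sigma)\le e^{CL}M$. Finally take the least $L$ with $Ce^{-cL}\le\varepsilon$. ∎

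## 4 Main theorems and applications

### 4.1 Every solution is $\sigma$-moderate

We first record the converse of Lemma 2.6(ii).

**Lemma 4.1.** *The datum $\mu$ of a moderate solution is diffuse.*

*Proof.* The datum of $u_\mu^\chi$ coincides with $\mu$ in the interior of $\{\chi=1\}$, so we may assume that $\mu$ has compact support. Theorem 3.1 gives $\sigma\le\mu$ of finite energy, hence diffuse, with $\|\sigma\|\ge(1-\varepsilon)\int u_\mu(T)$. This lower bound tends to $\|\mu\|$ as $\varepsilon,T\to0$. ∎

Let $\mathcal I$ be an upward directed family of finite diffuse measures. Its setwise supremum $\nu$ is a diffuse Borel measure, and $\int\eta\,d\nu=\sup_{\mu\in\mathcal I}\int\eta\,d\mu$ for Borel $\eta\ge0$. Moreover $\sup_{\mu\in\mathcal I}u_\mu$ is a $\sigma$-moderate solution. Indeed, an increasing sequence attains the supremum on a countable dense subset of $Q$, and then everywhere by equicontinuity.

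In particular, (1.3) defines a solution $u_\nu$ for every diffuse Borel measure $\nu$. For open $U$,
$$u_{\nu\mathbf 1_U}\le u_\nu\quad\text{agree initially in }U.\tag{4.1}$$
For finite $\nu$ this holds because the difference is nonnegative and tends weakly to $0$ in $U$. The general case follows by passing to the limit.

*Proof of Theorem 1.2(i).* The family $\mathcal I(u)=\{\mu\text{ finite}:u_\mu\le u\}$ is directed. Indeed, if $\mu,\mu'\in\mathcal I(u)$, any limit point of $S_t\max(u_\mu(\tau),u_{\mu'}(\tau))$ as $\tau\to0$ is a moderate solution between $\max(u_\mu,u_{\mu'})$ and $u$.

So $\underline u=\sup_{\mu\in\mathcal I(u)}u_\mu$ is $\sigma$-moderate, and $\underline u\le u$. Theorem 3.1, applied to $u^\chi$ with $\varepsilon\to0$, shows that $u^\chi(T)\le\underline u(T)$ for all $\chi$ and $T$. If $\chi=1$ on $B_d$ and $d\to\infty$, then $u^\chi(T)\to u(T)$ in $L^1_{\rm loc}$ by (2.9). Hence $\underline u=u$. ∎

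### 4.2 The precise trace

We now know that $\operatorname{tr}(u)$ is a diffuse Borel measure. The next two lemmas translate the order between solutions into an order on quasi-open sets. The separation argument in the first is in the spirit of [FP, BP1].

**Lemma 4.2.** *Let $u$ be a solution and $\nu=\operatorname{tr}(u)$. If $\mu$ is finite and diffuse, and $\mu(O)\le\nu(O)$ for all quasi-open $O$, then $u_\mu\le u$.*

*Proof.* By (C2) and Lemma 2.6(ii), we may assume that $\mu$ has finite energy and is supported in an open ball $B$. Let
$$\mathcal J=\{\sigma\in\mathcal I(u):\operatorname{supp}\sigma\subset\overline B,\ \mathcal E_1(\sigma)<\infty\}.$$
This set is convex, because $\mathcal I(u)$ is directed and contains every measure smaller than one of its elements. Regard $A\sigma:(x,\rho)\mapsto A_\rho\sigma(x)$ as an element of $L^p(\mathbb R^N\times(0,1),\rho\,dx\,d\rho)$. We claim that $A\mu$ lies in the closure of $A\mathcal J$.

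Otherwise, the Hahn–Banach theorem provides $\psi\in L^{p'}(\rho\,dx\,d\rho)$ such that
$$\int\eta_\psi\,d\mu>\sup_{\sigma\in\mathcal J}\int\eta_\psi\,d\sigma,\qquad\eta_\psi(y):=\int_0^1\rho^{1-N}\!\int_{B_\rho(y)}\psi(x,\rho)\,dx\,d\rho .\tag{4.2}$$
The function $\eta_{|\psi|}$ is lower semicontinuous. By (C1) and Hölder's inequality,
$$\operatorname{Cap}\{\eta_{|\psi|}>s\}\le C\big(\|\psi\|_{L^{p'}}/s\big)^{p'}.$$
Thus $\eta_\psi$ is defined outside a polar set, on which we set it equal to $0$.

Choose $\psi_j\in C_c(\mathbb R^N\times(0,1))$ with $\|\psi-\psi_j\|_{L^{p'}}\le4^{-j}$. The continuous functions $\eta_{\psi_j}$ converge uniformly to $\eta_\psi$ outside the open set $\bigcup_{j\ge n}\{\eta_{|\psi-\psi_j|}>2^{-j}\}$, whose capacity tends to $0$ as $n\to\infty$. So the sets $\{\eta_\psi>s\}$ are quasi-open, and
$$\int\eta_\psi\,d\mu\le\int_0^\infty\nu\big(B\cap\{\eta_\psi>s\}\big)\,ds=\int_B(\eta_\psi)_+\,d\nu\le\sup_{\sigma\in\mathcal J}\int\eta_\psi\,d\sigma .$$
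For the last step, restrict the elements of $\mathcal I(u)$ to $B\cap\{\eta_\psi>0\}$ and use (C2). This contradicts (4.2) and proves the claim.

Take $\sigma_n\in\mathcal J$ with $A\sigma_n\to A\mu$ in $L^p$. The masses are bounded, by (2.2). Any weak limit point has the same averages as $\mu$, so $\sigma_n\to\mu$ weakly. Also $\mathcal E_\delta(\sigma_n)\to\mathcal E_\delta(\mu)$ for $\delta\le1$. By Lemma 2.6(i), $u_\mu=\lim u_{\sigma_n}\le u$. ∎

**Lemma 4.3.** *Let $\nu$ be a diffuse Borel measure and let $u_\mu\le u_\nu$ be moderate. Then $\mu(O)\le\nu(O)$ for all quasi-open $O$.*

*Proof.* By inner regularity, we may assume that $\mu$ is carried by a compact subset of $O$, and that $O$ lies in an open ball $B$. Let $G\subset B$ be an open set such that $U=O\cup G$ is open.

By (2.10), for small $s$ the function $u_\mu(s)$ is supported in a fixed compact set $K\subset U$. By (4.1),
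$$\int(u_\mu-u_{\nu\mathbf 1_U})_+(s)\le\int_K(u_\nu-u_{\nu\mathbf 1_U})(s)\to0\qquad\text{as }s\to0.$$
Hence $u_\mu\le u_{\nu\mathbf 1_U}$, by (2.4).

Fix $T$ and $\varepsilon$, and let $\lambda\le\nu\mathbf 1_U$ be finite. By (2.3) and (2.10), $\int u_\lambda(T)\le C(B,T)$. Theorem 3.1 and (2.1) give $\sigma\le\lambda$ with $\mathcal E_1(\sigma)\le C(B,T,\varepsilon)$. Using (2.2),
$$(1-\varepsilon)\int u_\lambda(T)\le\|\sigma\|\le\nu(O)+\sigma(G)\le\nu(O)+C(B,T,\varepsilon)\operatorname{Cap}(G)^{1/p'}.$$
Taking the supremum over $\lambda$, we get the same bound for $(1-\varepsilon)\int u_\mu(T)$. Let $\operatorname{Cap}(G)\to0$, and then $\varepsilon,T\to0$. ∎

Let $\nu$ be a diffuse Borel measure. By (C3), there are quasi-open sets $O_n$ with $\nu(O_n)<\infty$ whose union $\mathcal R_\nu$ contains, up to a polar set, every quasi-open set of finite measure. Its complement $\mathcal S_\nu$ is the *singular set* of $\nu$. We have
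$$\nu\in\mathfrak T_p\iff\nu(E)=\infty\ \text{ for every nonpolar Borel set }E\subset\mathcal S_\nu.\tag{4.3}$$
Indeed, if $E\cap\mathcal S_\nu$ is nonpolar, the infimum in (1.2) is infinite. If $E\cap\mathcal S_\nu$ is polar, (1.2) holds automatically. To see this, choose open sets $U_n\supset E\cap O_n$ with $\nu((U_n\cap O_n)\setminus E)<2^{-n}\varepsilon$, and take $O=(E\cap\mathcal S_\nu)\cup\bigcup_n(U_n\cap O_n)$.

*Proof of Theorem 1.2(ii) and (iii).* Let $u$ be a solution and $\nu=\operatorname{tr}(u)$. By Lemma 4.2, $\mathcal I(u)$ is exactly the set of finite measures $\mu\le\nu$. So $u=u_\nu$, by part (i). This proves injectivity and the assertion on the order.

We check that $\nu\in\mathfrak T_p$. A nonpolar Borel set $E\subset\mathcal S_\nu$ carries a finite diffuse measure $\mu\ne0$, by (C1). For quasi-open $O$, either $\nu(O)=\infty$ or $\mu(O)=0$. Lemma 4.2 therefore gives $k\mu\in\mathcal I(u)$ for every $k$. Thus $\nu(E)=\infty$, and (4.3) applies.

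Conversely, let $\nu\in\mathfrak T_p$. It is $\sigma$-finite on $\mathcal R_\nu$, and by (4.3) it dominates every finite diffuse measure carried by $\mathcal S_\nu$. So $\nu$ is the supremum of the finite measures below it, and $\operatorname{tr}(u_\nu)\ge\nu$. The reverse inequality follows from Lemma 4.3 and (1.2).

For (iii), apply (4.1) to open sets $U\Subset\Omega$, for which $u_{\nu\mathbf 1_U}$ is moderate. If instead $U\not\subset\Omega$, then
$$\liminf_{t\to0}\int_Uu_\nu(t)\ge\sup_{\mu\in\mathcal I(u_\nu)}\mu(U)=\nu(U)=\infty.\qquad∎$$

### 4.3 The bilateral estimate

*Proof of Theorem 1.4.* Put $\varrho(x,t)=\sup\{\rho:t\,\Theta_\nu(x,\rho)^{m-1}\ge\rho^2\}$, so that $W_\nu=(\varrho^2/t)^{1/(m-1)}$. It suffices to prove
$$\varrho(x,t/C)\le r(x,t)\le\varrho(x,Ct).\tag{4.4}$$

*Step 1: upper bound.* By (1.3), it is enough to bound the scale $r$ of $u_\mu$, for finite $\mu\le\nu$ with $u_\mu(x,t)>0$. Take $\rho\in[r(x,t),C\ell(t)]$ from Lemma 2.4, and put $v=u_{\mu\mathbf 1_{B_\rho(x)}}$. Choose $T\le t$ with $C\ell(T)=\rho$. Then
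$$M:=\int v(T)\ge\int v(t)\ge c\,b(\rho,t).$$
Theorem 3.1 with $\varepsilon=1/2$, together with (2.1), gives $\sigma\le\nu\mathbf 1_{B_\rho(x)}$ with $\|\sigma\|\ge M/2$ and $\mathcal E_\rho(\sigma)\le C\|\sigma\|$. A small fixed multiple of $\sigma$ is admissible in Definition 1.3. Hence $\rho^N\Theta_\nu(x,\rho)\ge c\,b(\rho,t)$, and so $\varrho(x,Ct)\ge\rho\ge r(x,t)$.

*Step 2: lower bound.* Suppose that $t\,\Theta_\nu(x,\rho)^{m-1}\ge\rho^2$. There is an admissible $\sigma$ with $\|\sigma\|\ge b(\rho,t)/2$. For $\theta\le1/2$, let $\mu$ be the multiple of $\sigma$ with mass $\theta\,b(\rho,t)$. Then $\mu\le\nu$ and $\mathcal E_\rho(\mu)\le(2\theta)^{p-1}\|\mu\|$.

Take $T=c\,\theta^{1-m}t$, with $c$ so small that $\delta\le\rho$ in Lemma 2.5. That lemma and (2.5) show that $u_\mu(T)$ is supported in $\overline B_{2\rho}(x)$ and has mass at least $(1-C\theta^{p-1})\|\mu\|$. Fix $\theta$ so that this is at least $\|\mu\|/2$. Since $u\ge u_\mu$, there is $y\in\overline B_{2\rho}(x)$ with $r(y,T)\ge c\rho$. By (2.8), for a large fixed $K$,
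$$r^2(x,KT)\ge cK^\kappa\rho^2-4\rho^2\ge\rho^2 .$$
Thus $r(x,Ct)\ge\varrho(x,t)$. ∎

*Proof of Corollary 1.5.* Let $\nu(E)=0$ if $E\cap F$ is polar, and $\nu(E)=\infty$ otherwise. Then $\nu\in\mathfrak T_p$ and $u_\nu=\underline u_F$. By (4.1), this solution vanishes initially in $F^c$. Any solution $u$ with that property has $\operatorname{tr}(u)(F^c)=0$. Hence $\operatorname{tr}(u)\le\nu$ and $u\le u_\nu$.

For (1.5), put $\tilde\sigma(E)=\rho^{\frac2{p-1}-N}\sigma(x+\rho E)$. Then $\mathcal E_1(\tilde\sigma)/\|\tilde\sigma\|=\mathcal E_\rho(\sigma)/\|\sigma\|$. By homogeneity and (C1), the supremum of the masses of the measures carried by a Borel set $E$ with $\mathcal E_1(\tilde\sigma)\le\|\tilde\sigma\|$ is comparable to $\operatorname{Cap}(E)$. ∎

### 4.4 Applications

By (4.4), the time $t_*(x)=\inf\{t:u(x,t)>0\}$ at which a solution with trace $\nu$ reaches the point $x$ satisfies
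$$t_*(x)\approx\inf_{\rho>0}\rho^2\,\Theta_\nu(x,\rho)^{1-m}.$$
Together with (1.5), this decides which points of a singular set have a waiting time.

**Proposition 4.4.** *Let $F$ be closed. Then $\overline u_F(x,t)=0$ for all small $t$ if and only if*
$$\limsup_{\rho\to0}\ \rho^{-\frac{2(q-1)}{(q-m)(m-1)}}\,C_{2/p,p'}\Big(\frac{F-x}\rho\cap B_1\Big)<\infty .$$

Our last result recovers the singular set from the behaviour of the solution on vertical lines.

**Proposition 4.5.** *Let $u$ be a solution with trace $\nu$. For every $x$,*
$$\int_0^1u^{q-1}(x,t)\,dt=\infty\iff\int_0^1\Theta_\nu(x,\rho)^{p-1}\rho\,d\rho=\infty .$$
*If $q\ge q_c$, the set of such points coincides with $\mathcal S_\nu$ up to a polar set.*

*Proof.* By (2.1), $\Theta_\nu(x,\rho')\ge c\,\Theta_\nu(x,\rho)$ for $\rho'\in[\rho,2\rho]$. Therefore
$$c\,\varrho(x,t/C)^{2\gamma}\le\int_0^\infty\mathbf 1_{\{t\,\Theta_\nu(x,\rho)^{m-1}\ge\rho^2\}}\,\rho^{2\gamma-1}d\rho\le\varrho(x,t)^{2\gamma}.$$
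Multiply by $t^{-\gamma}$ and integrate over $(0,1)$. The middle term becomes
$$\frac1{\gamma-1}\int_0^\infty\big(\Theta_\nu(x,\rho)^{p-1}\rho-\rho^{2\gamma-1}\big)_+\,d\rho .$$
The equivalence follows from (4.4) and from the bound $\Theta_\nu\le C\rho^{-2/(p-1)}$, given by (1.5) with $F=\mathbb R^N$.

Let $q\ge q_c$. A set $E$ is *thin* at $x$ if $\int_0^1(\rho^{-N}\operatorname{Cap}(E\cap B_\rho(x)))^{p-1}\rho\,d\rho<\infty$. By [AH, §§6.3–6.4], each of the following holds outside a polar set:

- a set is not thin at its own points;
- the complement of a quasi-open set $O$ is thin at the points of $O$;
- $\int_0^1(A_\rho\mu(x))^{p-1}\rho\,d\rho<\infty$, for a given finite measure $\mu$.

By (4.3) and (C1), $\Theta_\nu(x,\rho)\ge c\rho^{-N}\operatorname{Cap}(\mathcal S_\nu\cap B_\rho(x))$ for $\rho\le1$. So the integrals diverge at all points of $\mathcal S_\nu$ outside a polar set.

Next let $O$ be quasi-open with $\nu(O)<\infty$, and let $O^c$ be thin at $x$. Put $k(\rho)=\operatorname{Cap}(B_\rho(x)\setminus O)$ and $j(\rho)=\int_\rho^1s^{1-N(p-1)}ds$. Since points are polar, dominated convergence gives $k(\rho)^{p-1}j(\rho)\to0$ as $\rho\to0$.

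Let $\sigma$ be admissible for $\Theta_\nu(x,\rho)$, and put $\sigma'=\sigma\mathbf 1_{O^c}$. Either $\|\sigma\|\le2\nu(O\cap B_\rho(x))$ or $\|\sigma\|\le2\|\sigma'\|$. In the second case, (2.2) gives
$$\|\sigma'\|^p\le Ck(\rho)^{p-1}\mathcal E_1(\sigma')\le Ck(\rho)^{p-1}\big(\|\sigma'\|+j(\rho)\|\sigma'\|^p\big),$$
so that $\|\sigma'\|\le Ck(\rho)$ for small $\rho$. Thus, for small $\rho$,
$$\Theta_\nu(x,\rho)\le2A_\rho(\nu\mathbf 1_O)(x)+C\rho^{-N}k(\rho).$$
The integrals therefore converge at all points of $O$ outside a polar set. It remains to apply this to each $O_n$. ∎

## A Appendix

The following ratio inequality is of the type introduced in [FGSS]. We include a proof.

**Lemma A.1.** *Let $\xi$ be a continuous $\mathbb R^N$-valued martingale on a compact time interval, starting from $0$. Assume that each coordinate has total quadratic variation $2\Sigma>0$, and put $D=\sup|\xi|$. For $k>0$ and $n\ge0$,*
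$$\mathbb E\Big[\big(D+\sqrt\Sigma\big)^k\big(1+D/\sqrt\Sigma\big)^n\Big]\le C(N,k,n)\,\mathbb E\,\Sigma^{k/2}.$$
*The same holds conditionally on the initial $\sigma$-field.*

*Proof.* Let $\lambda>0$ and $i\ge1$. Apply the exponential martingale inequality [RY, Ch. IV] to the coordinates of $\xi$ after the first time $|\xi|$ reaches $\lambda$. This gives
$$\mathbb P\big(D>2^i\lambda,\ \Sigma\le\lambda^2\big)\le Ce^{-c4^i}\,\mathbb P(D\ge\lambda).$$
On $\{D\le4\sqrt\Sigma\}$ the integrand is at most $C\Sigma^{k/2}$. The complement of this event is covered by the events
$$\big\{\lambda/2<\sqrt\Sigma\le\lambda,\quad 2^i\lambda<D\le2^{i+1}\lambda\big\},\qquad\lambda\in2^{\mathbb Z},\ i\ge1.$$
Their total contribution is at most
$$C\sum_{i\ge1}2^{i(k+n)}e^{-c4^i}\sum_{\lambda\in2^{\mathbb Z}}\lambda^k\,\mathbb P(D\ge\lambda)\le C\,\mathbb ED^k\le C\,\mathbb E\,\Sigma^{k/2},$$
by the Burkholder–Davis–Gundy inequality. For the conditional version, apply the result under $\mathbb P(\cdot\mid E)$, for each event $E$ of positive probability in the initial $\sigma$-field. ∎
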